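\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[table]{xcolor}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{obs}[thm]{Observation}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sR}{\mathsf{R}}

\title{Deterministic Sketches for Connectivity Need Polynomially Many Bits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A well-known theorem of Ahn, Guha and McGregor states that the connectivity of an $n$-vertex graph can be decided from one message of $O(\log^3 n)$ bits per vertex, where each vertex sees only its own neighborhood. Their protocol needs shared randomness, and it has remained open whether polylogarithmic messages suffice for a deterministic protocol. The best known lower bound was $\Omega(\log^3 n)$, the same as in the randomized case.

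In this paper we show that deterministic protocols need messages of $\Omega(n^{1/3})$ bits. For graphs of degeneracy $d$, where $2\le d\le n^{1/3-\varepsilon}$, we obtain the tight bound $\Theta(d\log n)$, so deciding connectivity costs as much as reconstructing the graph. The same bounds hold for bipartiteness. Our proof resembles the strategy that Lampis used for first-order model checking on graphs of bounded pathwidth. We set aside a few terminals, rewire the graph so that its connectivity changes while every other vertex keeps its local type, and prepare so many places for this operation that a counting argument takes care of the terminals.
\end{abstract}

\section{Introduction}

Graph sketching asks which properties of a graph can be read off from short summaries of the neighborhoods of its vertices. In the distributed version of this question, each vertex of a graph on $\{1,\ldots,n\}$ knows its own name and the names of its neighbors. It sends one message to a referee, who must answer a question about the graph. The best-known result in this model is due to Ahn, Guha and McGregor \cite{AGM12}: if the vertices share a random string, then messages of $O(\log^3 n)$ bits let the referee find a spanning forest with high probability. This is optimal, both for finding a spanning forest \cite{NY19} and for deciding connectivity \cite{Yu21}.

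Much less is known when randomness is not available. Becker, Matamala, Nisse, Rapaport, Suchan and Todinca \cite{BMNRST11} studied the deterministic model in 2011. They showed that short messages cannot detect triangles or determine the diameter, and they left connectivity open. The bound of Yu \cite{Yu21} rules out messages of $O(\log n)$ bits, but no lower bound that also applies to the protocol of \cite{AGM12} can rule out polylogarithmic messages. With private randomness, $\widetilde O(\sqrt n)$ bits suffice \cite{HKTZZ19}. With no randomness at all, even improving on the naive protocol, in which each vertex sends its whole neighborhood, is a very recent result of Holm and Lolck \cite{HL26}. As they note, the deterministic lower bound for connectivity is still Yu's $\Omega(\log^3 n)$.

The closest result to ours is a theorem of Robinson and Tan \cite{RT25}: deterministically deciding $k$-edge connectivity requires messages of $\Omega(k)$ bits, for super-constant $k=O(\sqrt n)$. This bound grows with $k$ and says nothing about ordinary connectivity. Table~\ref{tab:state} summarizes the situation.

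\begin{table}[ht]
\centering
\begin{tabular}{l|l|l}
\hline
Protocol & Upper bound & Lower bound\\
\hline
Shared randomness & $O(\log^3 n)$ \cite{AGM12} & $\Omega(\log^3 n)$ \cite{Yu21}\\
Private randomness & $\widetilde O(\sqrt n)$ \cite{HKTZZ19} & $\Omega(\log^3 n)$ \cite{Yu21}\\
Deterministic & $n-1$, improved in \cite{HL26} & \cellcolor{green!30}$\Omega(n^{1/3})$ (Theorem~\ref{thm:main})\\
Deterministic, degeneracy $d$ & $O(d\log n)$ \cite{MT16} & \cellcolor{green!30}$\Omega(d\log n)$ (Theorem~\ref{thm:main})\\
\hline
\end{tabular}
\caption{Worst-case message length for deciding connectivity in one round. The shaded entries are new. The last row assumes $2\le d\le n^{1/3-\varepsilon}$ for a fixed $\varepsilon>0$.}\label{tab:state}
\end{table}

\paragraph*{Our result:} We prove that every deterministic protocol for connectivity has messages of $\Omega(n^{1/3})$ bits. Shared randomness therefore gives an exponential saving. The bound makes no assumption on how the messages are computed; in particular, they need not be linear functions of the neighborhoods. It also holds for bipartiteness. It degrades gracefully with a gap: telling connected graphs from graphs with more than $t$ components requires $\Omega((n/t)^{1/3})$ bits.

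We do not determine the optimal exponent for general graphs, but for sparse graphs our bound is tight. A graph of degeneracy $d$ can be reconstructed from deterministic messages of $O(d\log n)$ bits \cite{MT16}. We show that deciding its connectivity requires $\Omega(d\log n)$ bits whenever $2\le d\le n^{1/3-\varepsilon}$.

\paragraph*{High-level proof overview} Our proof has parallels with the algorithm of Lampis \cite{Lampis26} for first-order model checking on graphs of bounded pathwidth. That algorithm declares a few vertices, including the troublesome ones of high degree, to be terminals. It then applies a rewiring operation that changes the connectivity of the graph but preserves the local type of every non-terminal. The operation is applied in more places than a formula can count, and all these places share the same terminals. We borrow this view of rewiring, with the message of a vertex in the role of its local type. Our goal is a disconnected graph and a connected graph in which every vertex sends the same $s$-bit message.

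Our operation has to be different, because a message can depend on the names of the neighbors. Using an error-detecting code, a vertex notices every change to $o(s/\log n)$ of its edges, so exchanging the endpoints of a few edges will not go unseen. However, by the pigeonhole principle a vertex can usually \emph{absorb} one new edge by also changing its edges to a set of $O(s)$ other vertices. To add an edge $x_0x_1$, we let each endpoint absorb it into a private set of $O(s)$ \emph{buffer} vertices. Each buffer vertex has now gained or lost at most one edge, and it absorbs this change into a set of $O(s)$ terminals. The result is a gadget that adds or removes the edge $x_0x_1$ without changing the message of any non-terminal.

The terminals send $O(s^2)$ bits in total. If we attach many more than $s^2$ gadgets to them, two settings of the gadgets must produce the same messages. This alone is not enough. We want the graph to have a left and a right side, with no edge between them in the first setting and some edge between them in the second. If every gadget simply switched a crossing edge on or off, the terminals could defeat us by counting the gadgets that are on.

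To prevent this, we give each of $x_0,x_1$ a buffer on both sides, and we postpone the decision of which side each of them belongs to. This is possible because they are never adjacent to a terminal. A gadget now has four moves. It can add the edge with $x_0$ on the left and $x_1$ on the right, add it with the sides exchanged, remove it with both endpoints on the left, or remove it with both on the right. From the point of view of the terminals, these moves form a directed cycle of length four, so no counter can increase consistently along them. A rank argument makes this precise and gives two settings with equal messages that differ by at most one move in each gadget. No move starts with a crossing edge, and at least one move ends with one. Only then do we choose the sides. We use $O(s^2)$ gadgets with $O(s)$ vertices each, which explains the exponent $1/3$.

\paragraph*{Paper organization} Section~\ref{sec:defs} contains definitions. The proof then proceeds as follows.
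\begin{enumerate}
\item Section~\ref{sec:basic} gives two counting lemmas. One handles a single non-terminal and the other handles all the terminals together.
\item Section~\ref{sec:operations} constructs the gadgets, shows that every protocol admits many disjoint ones, and defines the rewiring operation.
\item Section~\ref{sec:final} combines these tools and derives the lower bounds.
\end{enumerate}

\paragraph*{Other related work} Fooling a local observer by exchanging the endpoints of two edges is a classical way to prove that connectivity is not definable in a logic; see Fagin, Stockmeyer and Vardi \cite{FSV95}. The rewiring operation of \cite{Lampis26} grows out of this argument. Pai and Pemmaraju \cite{PP19} use such edge crossings in the broadcast congested clique, which is the multi-round version of our model. They observe that the method stops working once vertices know the names of their neighbors, and for that case they reduce from two-party communication complexity. Two parties can decide connectivity with $O(n\log n)$ bits in total, so a direct reduction of this kind gives only $\Omega(\log n)$ bits per vertex.

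Using a small set of high-degree vertices, whose messages carry little information in total, is also a feature of the lower bounds in \cite{NY19,Yu21}. Pairs of neighborhoods that produce the same message are central to \cite{RT25}. Additional rounds make the problem easier: there are deterministic protocols with $O(1/\varepsilon)$ rounds of $O(n^\varepsilon\log n)$ bits \cite{MT16}, and with $O(\log n/\log\log n)$ rounds of $O(\log n)$ bits \cite{JN17}.

\section{Definitions and Preliminaries}\label{sec:defs}

All graphs are finite, simple and undirected, and $N_G(v)$ is the set of neighbors of $v$ in $G$. We write $[n]=\{1,\ldots,n\}$ and $\Z_4$ for the integers modulo $4$. Logarithms have base $2$. A graph is \emph{$d$-degenerate} if its vertices can be deleted one by one so that each has degree at most $d$ when it is deleted.

\begin{defi}
Let $s\ge1$ be an integer. An \emph{$s$-bit sketch} on a vertex set $V$ is a family $h=(h_v)_{v\in V}$ of functions $h_v:2^{V\setminus\{v\}}\to\{0,1\}^s$. The \emph{message} of $v$ in a graph $G$ on $V$ is $h_v(N_G(v))$. Two graphs on $V$ are \emph{$h$-equivalent} if every vertex has the same message in both.
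\end{defi}

A \emph{deterministic protocol with $s$-bit messages} consists of an $s$-bit sketch on $[n]$ and an arbitrary function, the referee, that maps the ordered list of messages to an answer. It must therefore give the same answer on any two $h$-equivalent graphs. There is no restriction on computation, and the functions may depend on $n$ in any way. Messages of variable length at most $s$ can be encoded with exactly $s+1$ bits, so fixing the length makes no difference to our asymptotic bounds.

For comparison with our lower bound we recall a known protocol. It uses the power sums of \cite{BMNRST11}; the bound $O(d\log n)$ appears in \cite{MT16}.

\begin{lem}\label{lem:upper}
There is a deterministic protocol with $O(d\log n)$-bit messages that reconstructs every $d$-degenerate graph on $[n]$.
\end{lem}

\begin{proof}
Fix a prime $\pi$ with $n<\pi\le2n$. Vertex $v$ sends $\sum_{u\in N_G(v)}u^j \bmod \pi$ for $j=0,\ldots,2d-1$. The first sum is its degree. Vandermonde matrices are nonsingular, so different sets of size at most $d$ have different lists of sums. The referee finds a vertex of degree at most $d$, recovers its neighbors, subtracts its contribution from their sums, and repeats on the remaining graph.
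\end{proof}

\paragraph*{Parameters} Until the end of Lemma~\ref{lem:main} we fix integers $s\ge1$ and $d\ge2$, and an $s$-bit sketch $h$ on a set $V$. We put
\[
z=\lfloor d\,2^{s/d}\rfloor,\qquad m=16z,\qquad k=10ms.
\]
Here $d$ will bound the degrees of non-terminals, $m$ will be the size of a buffer, and $k$ will be the number of gadgets. A reader interested only in general graphs may take $d=s$, so that $m=O(s)$ and $k=O(s^2)$.

\section{Two Basic Lemmas}\label{sec:basic}

This section contains our two counting tools. The first is an application of the pigeonhole principle. The second is a variant of a known rank argument. We prove both in the form in which we need them.

\subsection{Neighborhoods with the Same Message}

We first make precise what it means for a vertex to hide one new edge by changing other edges.

\begin{defi}\label{def:absorb}
Let $v,x\in V$ be distinct and let $Q\subseteq V\setminus\{v,x\}$. We say that $v$ \emph{absorbs $x$ into $Q$} if there are sets $N^0\subseteq Q$ and $N^1\subseteq Q\cup\{x\}$, each of size at most $d$, such that $x\in N^1$ and $h_v(N^0)=h_v(N^1)$.
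\end{defi}

A vertex may use one bit of its message to report whether $x$ is a neighbor, in which case it cannot absorb $x$. The next lemma says that there are few such exceptions in any set.

\begin{lem}\label{lem:absorb}
Let $v\in V$ and $U\subseteq V\setminus\{v\}$. For all but at most $z$ vertices $x\in U$, the vertex $v$ absorbs $x$ into $U\setminus\{x\}$.
\end{lem}

\begin{proof}
Let $X$ be the set of exceptions and suppose that $|X|>z$. Then $|X|>d\,2^{s/d}\ge d$, so
\[
\binom{|X|}{d}\ge\left(\frac{|X|}{d}\right)^d>2^s.
\]
Hence two different $d$-element sets $N^0,N^1\subseteq X$ have the same image under $h_v$. Take $x\in N^1\setminus N^0$. These two sets show that $v$ absorbs $x$ into $U\setminus\{x\}$, which contradicts $x\in X$.
\end{proof}

\subsection{Steps Around a Cycle}

Each gadget will have four states, arranged in a directed cycle, and will be able to move forward by one step. We need to find such a move inside every large set of state vectors.

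\begin{defi}\label{def:step}
A pair $(p,p')$ of vectors in $\Z_4^k$ is a \emph{step} if $p'_i\in\{p_i,p_i+1\}$ for every $i\in[k]$. It is a \emph{connecting step} if, in addition, $(p_i,p'_i)=(0,1)$ for some $i$.
\end{defi}

The following proof is the linear-algebraic argument used to bound the Sperner capacity of directed cycles \cite{CFGLS93,Blokhuis93,Alon98}. The only change is that we insist on the use of one prescribed arc.

\begin{lem}\label{lem:cycle}
If $F\subseteq\Z_4^k$ and $|F|>3^k$, then there is a connecting step $(p,p')$ with $p,p'\in F$.
\end{lem}

\begin{proof}
Let $A$ be the real matrix indexed by $\Z_4\times\Z_4$ with $A_{a,a}=1$ and $A_{a,a+1}=-1$ for all $a$, and with all other entries zero. Each row sums to zero, so $A$ has rank at most $3$. Its Kronecker power $A^{\otimes k}$, whose $(p,p')$ entry is $\prod_iA_{p_i,p'_i}$, has rank at most $3^k$.

Let $B$ be obtained from $A$ by setting the entry $(0,1)$ to zero. If we list $\Z_4$ in the order $1,2,3,0$, then $B$ is upper triangular with ones on the diagonal. The same is true of $B^{\otimes k}$ in the corresponding lexicographic order. Every principal submatrix of $B^{\otimes k}$ is therefore nonsingular.

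The matrices $A^{\otimes k}$ and $B^{\otimes k}$ differ exactly at the connecting steps. If $F\times F$ contained no connecting step, they would agree on $F\times F$. Then $A^{\otimes k}$ would have rank at least $|F|>3^k$, a contradiction.
\end{proof}

\section{Rewiring Operations on Graphs with Terminals}\label{sec:operations}

We now build the operation that only the terminals can notice. Section~\ref{sec:ports} deals with one endpoint of the edge that we wish to add or remove. Section~\ref{sec:gadgets} assembles gadgets and finds many of them. Section~\ref{sec:rewiring} turns any step into a pair of graphs.

\subsection{Ports}\label{sec:ports}

A port lets a vertex $x$ hide an edge to $y$ by passing the change through a buffer $Q$ to a set of terminals $T$.

\begin{defi}\label{def:port}
Let $\{x\},\{y\},Q,T$ be pairwise disjoint subsets of $V$, and let
\[
Q^*=\{g\in Q\mid g\text{ absorbs }x\text{ into }T\}.
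\]
The tuple $(x,y,Q,T)$ is a \emph{port} if $x$ absorbs $y$ into $Q^*$. We call $x$ its \emph{owner} and $Q$ its \emph{buffer}.
\end{defi}

For every port we fix witnesses for all these absorptions, once and for all. Thus we have sets
\[
N^0\subseteq Q^*,\qquad y\in N^1\subseteq Q^*\cup\{y\},\qquad\text{with } h_x(N^0)=h_x(N^1),
\]
and for every $g\in Q^*$ we have sets
\[
R_g^0\subseteq T,\qquad x\in R_g^1\subseteq T\cup\{x\},\qquad\text{with } h_g(R_g^0)=h_g(R_g^1).
\]
All these sets have size at most $d$. For each \emph{position} $b\in\{0,1\}$ of the port we define two sets of edges.
\begin{enumerate}
\item The \emph{inner edges} join $x$ to the vertices of $N^b\cap Q$.
\item The \emph{outer edges} join each $g\in Q^*\cap N^b$ to the vertices of $R_g^1\setminus\{x\}$, and each $g\in Q^*\setminus N^b$ to the vertices of $R_g^0$.
\end{enumerate}
Only the outer edges are incident to $T$.

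\begin{obs}\label{obs:port}
For $b\in\{0,1\}$, let $P^b$ be the graph on $V$ formed by the inner and outer edges of a port $(x,y,Q,T)$ in position $b$, together with the edge $xy$ if $b=1$. Every vertex of $Q\cup\{x\}$ has degree at most $d$ in $P^0$ and $P^1$, and has the same message in both.
\end{obs}

\begin{proof}
The neighborhood of $x$ in $P^b$ is $N^b$. The neighborhood of a vertex $g\in Q^*$ is $R_g^1$ if $g\in N^b$, and $R_g^0$ otherwise. The vertices of $Q\setminus Q^*$ are isolated in both graphs.
\end{proof}

The sketch is fixed before we choose the vertices, so a random choice is likely to work.

\begin{lem}\label{lem:random}
Suppose that $|V|\ge2m+2$. Choose $(x,y,Q,T)$ uniformly at random, subject to $\{x\},\{y\},Q,T$ being pairwise disjoint and $|Q|=|T|=m$. The probability that $(x,y,Q,T)$ is not a port is at most $1/8$.
\end{lem}

\begin{proof}
Let $U$ be the set of vertices of $Q\cup\{y\}$ that absorb $x$ into $T$. Then $Q^*=U\setminus\{y\}$.

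First condition on $y$ and on the set $T\cup\{x\}$. The vertex $x$ is uniform in this set. By Lemma~\ref{lem:absorb}, applied to $y$ and $T\cup\{x\}$, we have $y\notin U$ with probability at most $z/(m+1)$.

Next, condition instead on $x$, on $T$, and on the set $Q\cup\{y\}$. These determine $U$, and $y$ is uniform in $Q\cup\{y\}$. By Lemma~\ref{lem:absorb}, applied to $x$ and $U$, there are at most $z$ choices of $y\in U$ for which $x$ fails to absorb $y$ into $U\setminus\{y\}$. So the probability that $y\in U$ and the tuple is not a port is at most $z/(m+1)$.

The total probability of failure is at most $2z/(m+1)<1/8$.
\end{proof}

\subsection{Finding Many Gadgets}\label{sec:gadgets}

Our graphs will have a left side $\sL$ and a right side $\sR$. We use four pairwise disjoint sets $T^{\sigma,j}$ of size $m$, indexed by $\sigma\in\{\sL,\sR\}$ and $j\in\{0,1\}$. Their $4m$ vertices are the \emph{terminals}. Having two sets on each side will keep the graphs bipartite.

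\begin{defi}\label{def:gadget}
A \emph{gadget} consists of two vertices $x_0,x_1$, called \emph{pivots}, and four sets $Q^{\sigma,j}$ of size $m$, such that
\[
(x_j,\;x_{1-j},\;Q^{\sigma,j},\;T^{\sigma,j})
\]
is a port for all $\sigma\in\{\sL,\sR\}$ and $j\in\{0,1\}$. We refer to it as port $(\sigma,j)$ of the gadget. The $4m+2$ vertices of a gadget must be distinct non-terminals.
\end{defi}

Each pivot thus owns one port on each side.

\begin{lem}\label{lem:gadgets}
If $|V|\ge82m^2s$, then the terminal sets can be chosen so that there are $k$ pairwise vertex-disjoint gadgets.
\end{lem}

\begin{proof}
Since $m\ge32$, we have
\[
4m+2k(4m+2)=4m+80m^2s+40ms\le82m^2s.
\]
Order $V$ uniformly at random. Use consecutive segments of the order for the four terminal sets and for $2k$ candidates, each consisting of two vertices and four sets of size $m$. For each candidate, each of the four tuples in Definition~\ref{def:gadget} has the distribution of Lemma~\ref{lem:random}. By the union bound, the candidate is a gadget with probability at least $1/2$. The expected number of gadgets is at least $k$, so some order gives at least $k$.
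\end{proof}

\subsection{Rewiring Operation}\label{sec:rewiring}

Fix terminal sets and $k$ disjoint gadgets as in Lemma~\ref{lem:gadgets}. A gadget has a \emph{state} in $\Z_4$, which determines the positions of its four ports according to Table~\ref{tab:states}.

\begin{table}[ht]
\centering
\begin{tabular}{c|cccc|l|l}
\hline
State & $(\sL,0)$ & $(\sL,1)$ & $(\sR,0)$ & $(\sR,1)$ & Ports that change next & Edge $x_0x_1$\\
\hline
$0$ & $0$ & $0$ & $0$ & $0$ & $(\sL,0)$ and $(\sR,1)$ & added across\\
$1$ & $1$ & $0$ & $0$ & $1$ & $(\sR,0)$ and $(\sL,1)$ & added across\\
$2$ & $1$ & $1$ & $1$ & $1$ & $(\sL,0)$ and $(\sL,1)$ & removed on the left\\
$3$ & $0$ & $0$ & $1$ & $1$ & $(\sR,0)$ and $(\sR,1)$ & removed on the right\\
\hline
\end{tabular}
\caption{The positions of the four ports in each state. The last two columns describe the move from that state to the next one, modulo $4$.}\label{tab:states}
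\end{table}

We use two facts that can be read from the table. In every move, exactly one port of each pivot changes, and both change in the same direction. If the two changing ports are on different sides, they change from position $0$ to position $1$.

\begin{defi}[Rewiring]\label{def:rewiring}
Let $(p,p')$ be a step. A port of gadget $i$ is \emph{active} if its positions in the states $p_i$ and $p'_i$ differ. For $q\in\{p,p'\}$, put each gadget $i$ in state $q_i$, and let $G_q$ be the graph on $V$ with the following edges:
\begin{enumerate}
\item the outer edges of every port, in its current position;
\item the inner edges of every active port, in its current position;
\item the edge $x_0x_1$ of every gadget that has two active ports currently in position $1$.
\end{enumerate}
The \emph{rewiring operation} for $(p,p')$ replaces $G_p$ by $G_{p'}$.
\end{defi}

Both graphs depend on the whole step, because the step determines which ports are active. An inactive port keeps its outer edges but is detached from its owner. Its buffer vertices may then send messages other than those of Observation~\ref{obs:port}. This does no harm, since their neighborhoods are the same in the two graphs. Keeping these outer edges is what prevents the terminals from learning which ports are active.

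\begin{lem}\label{lem:rewire}
Let $(p,p')$ be a step.
\begin{enumerate}
\item Every non-terminal has degree at most $d$ in $G_p$ and $G_{p'}$, and has the same message in both.
\item For $q\in\{p,p'\}$, the neighborhood of each terminal in $G_q$ is determined by $q$ alone.
\item Both graphs are $d$-degenerate, and they have a common proper $2$-coloring.
\end{enumerate}
\end{lem}

\begin{proof}
For the first claim we go through the kinds of non-terminals. A vertex outside all gadgets is isolated in both graphs. So is a pivot of a gadget $i$ with $p_i=p'_i$.

A buffer vertex of an inactive port is incident only to outer edges of that port. The port has the same position in both graphs, so the vertex has the same neighborhood in both. This neighborhood has size at most $d$.

Every remaining non-terminal is the owner or a buffer vertex of exactly one active port. Suppose that this port has position $b$ in $G_q$. The other active port of the gadget also has position $b$, so the edge between the pivots is present exactly when $b=1$. The owner's second port is inactive and contributes no edge at the owner. Hence the owner and the buffer vertices have the same neighborhoods in $G_q$ as in the graph $P^b$ of Observation~\ref{obs:port}. That observation proves the claim.

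For the second claim, all edges incident to terminals are outer edges. They are included for every port, active or not, and depend only on its position.

For the third claim, deleting all non-terminals first shows that both graphs are $d$-degenerate, as the terminals form an independent set. Give color $j$ to the pivots $x_j$ and to the terminals in $T^{\sigma,j}$. Give color $1-j$ to the buffers $Q^{\sigma,j}$, and color $0$ to all other vertices. Each of the three kinds of edges joins different colors.
\end{proof}

It remains to check the effect of the operation on connectivity.

\begin{lem}\label{lem:cut}
If $(p,p')$ is a connecting step, then there is a partition $V=V_\sL\cup V_\sR$ such that $G_p$ has no edge between the two parts and $G_{p'}$ has at least one.
\end{lem}

\begin{proof}
Put the terminal sets $T^{\sigma,j}$ and all buffers $Q^{\sigma,j}$ in $V_\sigma$. If a pivot owns an active port $(\sigma,j)$, put it in $V_\sigma$. This is well defined, since a pivot owns at most one active port. Put all remaining vertices in $V_\sL$.

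In both graphs, every inner and outer edge has its endpoints in the same part. Only an edge between two pivots can cross the partition, and only if the two active ports of their gadget are on different sides. These ports then have position $0$ in $G_p$ and position $1$ in $G_{p'}$. So the edge is absent from $G_p$ and present in $G_{p'}$. Since the step is connecting, some gadget moves from state $0$ to state $1$, and its active ports are on different sides.
\end{proof}

\section{Putting Everything Together}\label{sec:final}

Given a sketch with short messages, we now do the following.
\begin{enumerate}
\item Find many gadgets that share a small set of terminals.
\item Group the state vectors according to the messages of the terminals, and find a connecting step inside one group.
\item Apply the rewiring operation. This gives two equivalent graphs and a cut that is empty in only one of them.
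\item Add the same auxiliary edges to both graphs to make each side of the cut connected.
\end{enumerate}
The first three steps form our main lemma.

\begin{lem}\label{lem:main}
If $|V|\ge82m^2s$, then there are $h$-equivalent $d$-degenerate graphs $G,G'$ on $V$ with a common proper $2$-coloring, and a partition $V=V_\sL\cup V_\sR$, such that $G$ has no edge between the two parts and $G'$ has at least one.
\end{lem}

\begin{proof}
Take the terminals and the $k$ gadgets of Lemma~\ref{lem:gadgets}. For $q\in\Z_4^k$, put each gadget $i$ in state $q_i$ and consider the graph formed by the outer edges of all ports. Let $\mu(q)$ be the list of the messages of the $4m$ terminals in this graph. The function $\mu$ takes at most $2^{4ms}$ values. Since $(4/3)^{10}>16$, we have
\[
2^{4ms}=16^{ms}<(4/3)^{10ms}=(4/3)^k.
\]
Hence $\mu$ is constant on some set of more than $3^k$ vectors. By Lemma~\ref{lem:cycle}, there is a connecting step $(p,p')$ with $\mu(p)=\mu(p')$.

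Let $G=G_p$ and $G'=G_{p'}$ be the graphs of Definition~\ref{def:rewiring} for this step. The terminals are incident only to outer edges, so their messages are $\mu(p)$ in $G$ and $\mu(p')$ in $G'$. The non-terminals have equal messages by Lemma~\ref{lem:rewire}. Thus the graphs are $h$-equivalent. Lemma~\ref{lem:rewire} also gives the degeneracy bound and the coloring, and Lemma~\ref{lem:cut} gives the partition.
\end{proof}

For the last step we reserve a private neighbor for every vertex before applying the lemma. These neighbors can be linked afterwards, when the partition is known. Holm and Lolck \cite{HL26} use such mirror vertices to reduce the computation of connected components to connectivity.

\begin{lem}\label{lem:mirror}
Let $s,t\ge1$ and $d\ge2$ be integers, and let $n\ge2^{16}\,t\,d^3\,8^{s/d}$. For every $s$-bit sketch $h$ on $[n]$ there are:
\begin{enumerate}
\item two $h$-equivalent $d$-degenerate bipartite graphs, of which one is connected and the other has exactly $t+1$ components;
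\item two $h$-equivalent $d$-degenerate graphs, of which exactly one is bipartite.
\end{enumerate}
\end{lem}

\begin{proof}
Define $m$ as in Section~\ref{sec:defs} and let $M=82m^2s$. We have $m\le16d\,2^{s/d}$ and $s\le d\,2^{s/d}$. Therefore $M\le20992\,d^3\,8^{s/d}$, and $t(2M+4)\le n$. This lets us choose the following distinct vertices in $[n]$:
\begin{itemize}
\item sets $V_1,\ldots,V_t$, each of size $M$;
\item a \emph{mirror} $\bar v$ for every $v\in V_1\cup\cdots\cup V_t$;
\item two \emph{anchors} $a_i^0,a_i^1$ for every $i\in\{0,\ldots,t\}$.
\end{itemize}

On each $V_i$ define an $s$-bit sketch by $h'_v(S)=h_v(S\cup\{\bar v\})$. Apply Lemma~\ref{lem:main} to it. We obtain graphs $G_i,G'_i$, a common proper coloring $c_i:V_i\to\{0,1\}$, and a partition $V_i=V_{i,\sL}\cup V_{i,\sR}$.

Let $H$ be the union of the graphs $G_i$, and let $H'$ be the union of the graphs $G'_i$. Add the following edges to both.
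\begin{itemize}
\item Join $a_i^0$ to $a_i^1$ for each $i$, and join each vertex of $V_1\cup\cdots\cup V_t$ to its mirror.
\item For $v\in V_{i,\sL}$, join $\bar v$ to $a_{i-1}^{c_i(v)}$. For $v\in V_{i,\sR}$, join $\bar v$ to $a_i^{c_i(v)}$.
\item Join every unused vertex of $[n]$ to $a_0^0$.
\end{itemize}

A vertex $v\in V_i$ sends $h'_v(N_{G_i}(v))$ in $H$ and $h'_v(N_{G'_i}(v))$ in $H'$, and these are equal. Every other vertex has the same neighborhood in both graphs. So $H$ and $H'$ are $h$-equivalent.

The added edges alone form $t+1$ components $C_0,\ldots,C_t$, where $C_i$ contains the anchors $a_i^0,a_i^1$. We have $V_{i,\sL}\subseteq C_{i-1}$ and $V_{i,\sR}\subseteq C_i$. No edge of $G_i$ joins two of these components, so $H$ has exactly $t+1$ components. Some edge of $G'_i$ joins $C_{i-1}$ to $C_i$, so $H'$ is connected.

Extend the colorings $c_i$ by giving color $j$ to $a_i^j$, the color opposite to that of $v$ to $\bar v$, and color $1$ to the unused vertices. This coloring is proper for both graphs. For degeneracy, first delete the mirrors and the unused vertices, which have degree at most $2\le d$. What remains is the disjoint union of a matching on the anchors and $t$ graphs that are $d$-degenerate. This proves the first statement.

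For the second statement, add the edge $a_0^0a_1^0$ to both graphs. Its endpoints still have the same neighborhoods in both, so the graphs remain $h$-equivalent. They remain $d$-degenerate, because the anchors still induce a forest. In $H$ the new edge joins two components of a bipartite graph, so the result is bipartite. In $H'$ it joins two vertices of the same color in a connected bipartite graph, so it closes an odd cycle.
\end{proof}

\begin{thm}\label{thm:main}
Consider deterministic protocols with $s$-bit messages for graphs on $[n]$.
\begin{enumerate}
\item If $n\ge2^{22}$, then deciding connectivity requires $s>n^{1/3}/81$. The same holds for deciding bipartiteness.
\item For $d\ge2$, deciding either property on $d$-degenerate graphs requires
\[
s>\frac d3\log\frac{n}{2^{16}d^3}.
\]
For every fixed $\varepsilon>0$ and $2\le d\le n^{1/3-\varepsilon}$, the optimal message length is therefore $\Theta(d\log n)$.
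\item If $t\ge1$ and $n\ge2^{22}t$, then distinguishing connected graphs from graphs with more than $t$ components requires $s>(n/t)^{1/3}/81$.
\end{enumerate}
\end{thm}

\begin{proof}
A correct protocol cannot have two equivalent inputs with different answers. By Lemma~\ref{lem:mirror}, a protocol that distinguishes connected $d$-degenerate graphs from those with $t+1$ components must satisfy $n<2^{16}td^38^{s/d}$, that is,
\begin{equation}\label{eq:bound}
s>\frac d3\log\frac{n}{2^{16}td^3}.
\end{equation}
The same lemma gives \eqref{eq:bound} with $t=1$ for bipartiteness. This proves the lower bound in the second statement. The matching upper bound is Lemma~\ref{lem:upper}.

For the other two statements, take $d=\lfloor(n/(2^{19}t))^{1/3}\rfloor$, with $t=1$ for the first. The assumption on $n$ gives $d\ge2$. The logarithm in \eqref{eq:bound} is at least $3$, so $s>d$. As $s$ is an integer and $81^3>2^{19}$, we conclude that
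\[
s\ge d+1>\left(\frac{n}{2^{19}t}\right)^{1/3}>\frac{(n/t)^{1/3}}{81}.\qedhere
\]
\end{proof}

\section{Conclusions}

We have shown that connectivity has no deterministic sketch of polylogarithmic length, and that on graphs of small degeneracy it is as hard as reconstruction. The main remaining question is the right exponent for general graphs. In our construction each terminal sends $s$ bits, there are about $s$ terminals, and each gadget needs about $s$ private buffer vertices. If the gadgets could share their buffers, so that each cost only a constant number of vertices on average, the bound would become $\Omega(\sqrt n)$. The obstacle is that a shared buffer vertex could belong to an active and an inactive port at the same time.

Our proof also leaves open two neighboring models. It does not apply to private randomness, because it finds a single pair of equivalent graphs that depends on the sketch. The gap between $\Omega(\log^3n)$ and $\widetilde O(\sqrt n)$ therefore remains. Nor does it apply to two rounds, because after one round the pivots may know which side each of them is on. It would be interesting to know whether the rewiring operation can be nested so as to hide the sides for several rounds.

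\end{document}
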